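\documentclass[oneside]{amsart}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\K}{\mathcal{K}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\SW}{\mathit{SW}}

\title[Surfaces violating adjunction and definite lattices]{On surfaces violating the adjunction inequality and definite lattices bounded by knot surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth surface of genus $g$ and self-intersection $n\geqslant \max\{1,2g-1\}$, in any closed 4-manifold with $b^+=1$, is homologically a complex curve of genus at most $g$ in a rational surface. The bound on $n$ is optimal, and the fundamental group is arbitrary. For all such $g$ and $n$ we deduce a classification of the positive definite lattices bounded by $n$-surgeries on knots of slice genus at most $g$, and we give knots for which all of them occur, up to diagonal summands. The proofs combine $PU(2)$ monopoles, a lattice version of the termination of adjunction, and linear systems on rational surfaces.
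\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By a \emph{lattice} we mean a finitely generated free abelian group with an integer-valued symmetric bilinear form. Manifolds and embedded surfaces are smooth, compact, connected and oriented, unless we say otherwise. A 4-manifold $X$ determines the lattice $L_X=H_2(X;\Z)/\mathrm{Tor}$.

\begin{defn}
A lattice $L$ \emph{fills} a rational homology $3$-sphere $Y$ if $L\cong L_X$ for some $4$-manifold $X$ with $\partial X=Y$. No condition is placed on the homology of $X$.
\end{defn}

Which definite lattices fill a given $Y$? Donaldson's theorem \cite{Do} is the answer for $S^3$. Under hypotheses on torsion, Fr\o yshov \cite{Fr} treated the Poincar\'e sphere, Scaduto \cite{Sc} treated $+1$-surgery on knots of slice genus at most $2$, and Golla and Scaduto \cite{GS} passed to all positive integer surgeries $S^3_n(K)$ on these knots, leaving two cases open. For knots of arbitrary slice genus $g$, Naseri Sadr \cite{NS} settled the range $n>4g+3$. The lattices of \cite{GS} are all realized as orthogonal complements of spheres with singular points in homotopy rational surfaces. We prove that rational surfaces account for every filling, in every genus, as soon as $n\geqslant 2g-1$.

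Let $\mathrm{I}_{1,m}$ have orthogonal basis $h,e_1,\dots,e_m$ with $h^2=1$ and $e_i^2=-1$. Write $(a;b_1,\dots,b_m)$ for $ah-\sum b_ie_i$, and read missing entries as zero. We call such a vector $v$ \emph{standard} if
\[
v^2>0,\qquad b_1\geqslant\dots\geqslant b_m\geqslant 0,\qquad a\geqslant b_1+b_2+b_3,\qquad 3a>\textstyle\sum b_i,
\]
and we set $\eta(v)=\binom{a-1}{2}-\sum\binom{b_i}{2}$. In the hyperbolic plane $U=L_{S^2\times S^2}$ the standard vectors are the $(a,b)$ with $a,b\geqslant1$, and $\eta(a,b)=(a-1)(b-1)$. In both cases $L(v)$ denotes the positive definite lattice $-v^\perp$.

Let $P_t$ be the boundary of a plumbing of two unknotted annuli with $t$ full twists each, with signs chosen so that $P_1$ is the right-handed trefoil. The sum $gP_t$ of $g$ copies of $P_t$ bounds a Seifert surface of genus $g$.

\begin{theorem}\label{thm:knots}
Let $g\geqslant0$ and $n\geqslant\max\{1,2g-1\}$.

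\emph{(i)} If $K$ has slice genus at most $g$, then every positive definite lattice that fills $S^3_n(K)$ is isomorphic to $L(v)$ for a standard vector $v$ with $v^2=n$ and $\eta(v)\leqslant g$.

\emph{(ii)} Each of these lattices fills $S^3_n(K)$ for some knot $K$ of slice genus at most $g$. Moreover, if $t$ is large in terms of $g$ and $n$, then each of them fills $S^3_n(gP_t)$ after adding a summand $\langle1\rangle^k$. When $v$ is primitive, these fillings can be chosen to have torsion-free homology.
\end{theorem}

Up to summands $\langle 1\rangle$ the list in (i) is finite and effective; see Lemma~\ref{lem:standard}. So the theorem determines, up to such summands, all positive definite fillings of each manifold $S^3_n(gP_t)$ with $t$ large. Part (i) comes from a statement about closed manifolds, which is our main result.

\begin{theorem}\label{thm:closed}
Let $Z$ be a closed $4$-manifold with $b^+(Z)=1$, and let $\Sigma\subset Z$ be a surface of genus $g$ with $\Sigma^2\geqslant\max\{1,2g-1\}$. Then there are a rational surface $R$ and an isometry $\phi\colon L_Z\to L_R$ with the following properties.
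\begin{enumerate}
\item[(i)] $\phi[\Sigma]$ is the class of a smooth connected complex curve of genus at most $g$.
\item[(ii)] If $\Sigma'\subset Z$ is any surface of positive square and $\phi[\Sigma']$ is the class of a smooth connected complex curve $C'$, then $g(\Sigma')\geqslant g(C')$.
\item[(iii)] If $b_1(Z)=0$, then $\phi$ matches the Seiberg--Witten invariants of $Z$ with those of $R$, in both chambers.
\end{enumerate}
\end{theorem}

The hypothesis says that $\Sigma$ has positive square and violates the inequality $2g-2\geqslant\Sigma^2$. A symplectic 4-manifold that contains a symplectic surface of this kind is rational or ruled, by work of McDuff, Liu, and Ohta and Ono \cite{McD,Liu,OO}. Theorem~\ref{thm:closed} is a homological counterpart of that result for arbitrary smooth manifolds. Its first case, $g=0$ and $\Sigma^2=1$, is Donaldson's theorem. The Enriques surface shows that $2g-1$ cannot be lowered for any $g\geqslant2$.

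The closest earlier work is the genus bound of Strle \cite{St}, extended by Dai, Ho and Li \cite{DHL}, which is sharp for $b^-\leqslant 9$. For larger $b^-$, certain characteristic vectors cut the positive cone of $L_Z$ into chambers. Strle's bound says that $[\Sigma]$ is far from the walls, but it does not say which chamber contains $[\Sigma]$. We show that the chamber must be that of a rational surface. Section~\ref{sec:examples} gives classes for which this makes a difference.

The new obstruction comes from the $PU(2)$ monopole cobordism of Pidstrigach and Tyurin \cite{PT}, in the form proved by Feehan and Leness \cite{FL1,FL2}. That this cobordism imposes relations on Seiberg--Witten invariants was exploited by Feehan, Kronheimer, Leness and Mrowka \cite{FKLM}, following a prediction of Mari\~no, Moore and Peradze \cite{MMP}. Such relations are often conditional on a conjecture about gluing. Here we avoid the conjecture, because a K\"ahler metric near $\Sigma$ makes the unwanted moduli spaces empty. The relation we obtain resembles the fact that a numerically connected divisor on a surface has non-negative arithmetic genus. It allows us to imitate, inside $L_Z$, the classical search for a rational curve by termination of adjunction.

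\subsubsection*{Outline.} Section~\ref{sec:lattices} contains the lattice theory. In Section~\ref{sec:obstructions} we derive the gauge-theoretic obstruction and prove Theorem~\ref{thm:knots} (i). In Section~\ref{sec:constructions} we construct curves and fillings, which proves Theorems~\ref{thm:closed} and~\ref{thm:knots} (ii).

\section{Distinguished lattices}\label{sec:lattices}

\subsection{Standard vectors}

Put $f_j=3h-e_1-\dots-e_j$. For a standard vector $v$ let $c(v)=v\cdot f_m$ if $v\in\mathrm{I}_{1,m}$, and $c(v)=v\cdot(2,2)$ if $v\in U$. Then $c(v)\geqslant1$ and
\begin{equation}\label{eq:genus}
2\eta(v)-2=v^2-c(v).
\end{equation}
Any $v=(a;b_1,\dots,b_m)$ can be written as
\begin{equation}\label{eq:decomp}
v=(a-b_1-b_2-b_3)h+(b_1-b_2)(h-e_1)+(b_2-b_3)(2h-e_1-e_2)+\sum_{j\geqslant3}(b_j-b_{j+1})f_j,
\end{equation}
and the coefficients are non-negative if $v$ is standard.

\begin{lemma}\label{lem:standard}
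Let $v=(a;b_1,\dots,b_m)$ be standard, with $v^2=n$. Then $a\leqslant3n$, so there are finitely many such $v$ up to appending zeros. If $m\geqslant3$ and $b_m\geqslant1$, then $m\leqslant4\eta(v)+5-n$.
\end{lemma}

\begin{proof}
The vector $v$ pairs positively with each vector on the right of \eqref{eq:decomp}. So $n$ is at least the sum of the coefficients, which is at least $a/3$.

Now let $m\geqslant 3$, $b_m\geqslant1$ and $w=v-f_m$. The coefficients of $w$ in \eqref{eq:decomp} are non-negative. Hence $w$ pairs non-negatively with $h$, $h-e_1$, $2h-e_1-e_2$, and with $f_j$ for $j\leqslant9$. For $j>9$ we have $w\cdot f_j\geqslant w\cdot f_m=c(v)+m-9>0$. Therefore $0\leqslant w^2=4\eta(v)+5-n-m$.
\end{proof}

\subsection{Characteristic vectors}

Let $H$ be a unimodular lattice of signature $(1,m)$. For a characteristic vector $\xi$ put $k(\xi)=(\xi^2+m-1)/8$. This is an integer, and
\begin{equation}\label{eq:k}
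k(\xi+2A)=k(\xi)+\tfrac12(A^2+\xi\cdot A).
\end{equation}
Let $\K=-\K$ be the set of characteristic vectors with $k(\xi)\geqslant1$. If $H=N\oplus\langle-1\rangle^s$, then the projection $\xi_N$ of $\xi$ to $N$ satisfies $k(\xi_N)\geqslant k(\xi)$, with $k(\xi_N)$ computed in $N$.

For $x\in H$ with $x^2>0$ we set
\[
\K^+(x)=\{\xi\in\K:\xi\cdot x>0\},
\]
and we call $x$ \emph{regular} if no element of $\K$ is orthogonal to it. Since $x^\perp$ is negative definite, only finitely many $\xi\in\K$ have $|\xi\cdot x|$ below a given bound. A \emph{line class} is a vector $h$ with $h^2=1$ and $h^\perp\cong\langle-1\rangle^m$. Line classes are regular. If $H=N\oplus\langle-1\rangle^s$ and $N$ is odd, then $N$ contains a line class of $H$, by the classification of indefinite unimodular lattices.

\begin{lemma}\label{lem:cone}
Let $H=N\oplus\langle-1\rangle^s$ with $\mathrm{rk}(N)\leqslant10$. Let $x,y\in N$ satisfy $x^2\geqslant0$, $y^2>0$ and $x\cdot y>0$. If $\xi\in\K$ and $\xi\cdot x\neq0$, then $\xi\cdot x$ and $\xi\cdot y$ have the same sign.
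\end{lemma}

\begin{proof}
The projection $\xi_N$ is non-zero and $\xi_N^2\geqslant10-\mathrm{rk}(N)\geqslant0$. So $\xi_N$ or $-\xi_N$ lies in the half of the closed positive cone that contains $x$ and $y$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Suppose that $v$ is regular and $\K^+(v)=\K^+(h)$ for some line class $h$. Then $H$ can be identified with $\mathrm{I}_{1,m}$ so that $v$ is standard and $\K^+(v)=\K^+(1;0,\dots,0)$.
\end{lemma}

\begin{proof}
For any such $h$, the vectors $jh+\sum e_i$ with $j$ large and odd lie in $\K^+(v)$, so $h\cdot v>0$. Choose $h$ to minimize $a=h\cdot v$, and choose the $e_i$ so that $v=(a;b_1,\dots,b_m)$ with $b_1\geqslant\dots\geqslant b_m\geqslant0$.

Let $h'=2h-e_1-e_2-e_3$ if $m\geqslant3$, and $h'=3h-2e_1-2e_2$ if $m=2$. This is the image of $h$ under an integral reflection, so it is a line class, and $\K^+(h')=\K^+(h)$ by Lemma~\ref{lem:cone}. Thus $h'\cdot v\geqslant a$, which says that $a\geqslant b_1+b_2+b_3$. For $m\leqslant1$ this follows from $v^2>0$. Finally $f_m\in\K^+(h)$, so $3a>\sum b_i$.
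\end{proof}

\subsection{Termination of adjunction}\label{sec:termination}

In this subsection $\omega\in H$ is a regular vector, and we call $A\cdot\omega$ the \emph{area} of $A$. We assume that $\K^+(\omega)$ has a unique element $\kappa$ of least area, and that $k(\kappa)=1$. The vector $\kappa$ plays the role of the anticanonical class. Put
\[
\delta(A)=\tfrac12(A^2+\kappa\cdot A),\qquad\text{so that}\quad \delta(A+B)=\delta(A)+\delta(B)+A\cdot B.
\]
We call $A$ \emph{effective} if it has positive area and $\delta(A)\geqslant0$. By \eqref{eq:k}, the elements of $\K^+(\omega)$ are the vectors $\kappa+2A$ with $A$ zero or effective, and $k(\kappa+2A)=1+\delta(A)$. An effective vector $E$ is \emph{exceptional} if $E^2=-1$ and $\kappa\cdot E=1$.

\begin{prop}\label{prop:lattice}
Suppose that $H$ is odd and that the following condition holds.
\begin{itemize}
\item[$(*)$] If $C$ is effective, $C^2<0$, and $C$ is not exceptional, then there is an effective $B$ of smaller area with $B\cdot C\leqslant B^2$.
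\end{itemize}
Then $\K^+(\omega)=\K^+(h)$ for some line class $h$.
\end{prop}

\begin{proof}
There are effective vectors of non-negative square, for instance $\omega$. Let $A$ be one of least area. Call an effective vector \emph{small} if its area is less than that of $A$. Small vectors have negative square.

\smallskip
\textbf{Step 1.} \emph{Every small $C$ is a sum of pairwise orthogonal exceptional vectors. In particular $\delta(C)=0$.}

We argue by induction on the area, and we may assume that $C$ is not exceptional. Let $B$ be given by $(*)$. By induction $B$ is a sum of exceptional vectors, and $B\cdot C\leqslant B^2<0$. So one of these, say $E$, has $C\cdot E<0$. The vector $C-E$ has positive area, and
\[
\delta(C-E)=\delta(C)-1-C\cdot E\geqslant0 .
\]
So it is small, and by induction $C-E=\sum E_j$ with the $E_j$ exceptional and pairwise orthogonal. Now $\delta(C-E)=0$ forces $C\cdot E=-1$, that is, $\sum E\cdot E_j=0$. If some $E\cdot E_j$ were positive, then $E+E_j$ would be effective, of non-negative square, and of area at most that of $C$. This contradicts the choice of $A$. Hence $E\cdot E_j=0$ for all $j$.

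\smallskip
\textbf{Step 2.} \emph{We have $A\cdot B\geqslant0$ for every small $B$.}

By Step 1 we may take $B$ to be exceptional. If $A\cdot B<0$, then $A-B$ is effective by the computation above. It has positive square and smaller area than $A$, which is impossible.

\smallskip
\textbf{Step 3.} \emph{One of the following holds.}
\begin{itemize}
\item[(I)] \emph{$\xi\cdot A>A^2$ for all $\xi\in\K^+(\omega)$.}
\item[(II)] \emph{$\xi\cdot A\geqslant A^2$ for all $\xi\in\K^+(\omega)$, and $A=\kappa+E_1+\dots+E_s$ for some $s\geqslant0$ and pairwise orthogonal exceptional vectors $E_i$.}
\end{itemize}

Suppose that $\xi\in\K^+(\omega)$ has $\xi\cdot A\leqslant A^2$, and put $\xi_j=\xi-2jA$ for $j\geqslant0$. Then $\xi_j\cdot A\leqslant A^2$, so $k(\xi_j)$ is non-decreasing in $j$ by \eqref{eq:k}, and every $\xi_j$ lies in $\K$. Let $\xi_j$ be the last term of positive area. As $\omega$ is regular,
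\[
\xi_j=\kappa+2B,\qquad \xi_{j+1}=-\kappa-2B',
\]
where each of $B,B'$ is zero or effective. Subtracting gives $A=\kappa+B+B'$, so each of $B,B'$ is zero or small. By Step 1, $k(\xi_{j+1})=1$. Hence $k(\xi_0)=k(\xi_1)=1$, which means that $\xi\cdot A=A^2$. This proves the inequality in (II).

By Step 2 we also have $\kappa\cdot A\leqslant\xi_j\cdot A\leqslant A^2$. So we can repeat the argument with $\xi=\kappa$. Then $j=0$ and $B=0$ by the minimality of $\kappa$. Thus $A=\kappa+B'$, and Step 1 applies to $B'$.

\smallskip
\textbf{Step 4.} \emph{The conclusion holds in case \emph{(I)}.}

Here $|\xi\cdot A|>A^2$ for all $\xi\in\K$, and $\xi\cdot A$ has the sign of $\xi\cdot\omega$. We claim that $H=N\oplus\langle-1\rangle^{r}$ with $A\in N$ and $\mathrm{rk}(N)\leqslant2$. Granting this, we can make $N$ odd by adding one summand $\langle-1\rangle$ if necessary, and then Lemma~\ref{lem:cone} applies with $x=A$ and $y$ a line class in $N$.

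We use Elkies' theorem \cite{El}: a non-diagonal definite unimodular lattice of rank $r$ has a characteristic vector $\zeta$ with $|\zeta^2|\leqslant r-8$.

Suppose that $A^2=0$, and let $A_0$ be the primitive vector proportional to $A$. Choose $A'$ with $A_0\cdot A'=1$, and let $N$ be spanned by $A_0$ and $A'$. It is unimodular, and some multiple $\epsilon A_0$ is characteristic in it. If $N^\perp$ were not diagonal, Elkies' theorem would give an element $\epsilon A_0+\zeta$ of $\K$ orthogonal to $A$. This proves the claim when $A^2=0$.

Suppose that $A^2=s\geqslant1$. Let $\widetilde H=H\oplus\langle-1\rangle^{s-1}$, with new basis vectors $\varepsilon_1,\dots,\varepsilon_{s-1}$, and put $p=A-\sum\varepsilon_i$. Then $p^2=1$. If $p^\perp$ were not diagonal, Elkies' theorem would give $\zeta\in p^\perp$ such that $jp+\zeta$ is characteristic with $k(jp+\zeta)\geqslant1$ for every odd $j$. The projections $jA+\zeta_H$ would lie in $\K$, and one of them would have $|(jA+\zeta_H)\cdot A|\leqslant s$, a contradiction. So $p^\perp\cong\langle-1\rangle^{m+s-1}$.

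The vectors $\varepsilon_i-p$ lie in $p^\perp$, have square $-2$, and have pairwise products $-1$. Each involves two vectors of a diagonal basis of $p^\perp$, and shares at least one of them with $\varepsilon_1-p$. So together they involve at most $s$ basis vectors. The other basis vectors, at least $m-1$ in number, are orthogonal to $p$ and to every $\varepsilon_i$. They therefore lie in $H$ and are orthogonal to $A$. This proves the claim.

\smallskip
\textbf{Step 5.} \emph{The conclusion holds in case \emph{(II)}.}

Let $N$ be the orthogonal complement of $E_1,\dots,E_s$. Then $H=N\oplus\langle-1\rangle^s$ and $A=\kappa_N$. So $A$ is characteristic in $N$, and $A^2=\kappa^2+s=10-\mathrm{rk}(N)$. If $A^2>0$, then $\mathrm{rk}(N)\leqslant9$ and $\xi\cdot A>0$ on $\K^+(\omega)$, and we conclude as at the start of Step 4.

Suppose that $A^2=0$, so that $\mathrm{rk}(N)=10$ and $\kappa\cdot A=0$. The vector $A$ is primitive, since otherwise the primitive vector on its ray would be effective, of square zero and of smaller area. A unimodular lattice with a primitive characteristic vector is odd. So $N$ contains a line class $h$ with $h\cdot A>0$.

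Let $\xi\in\K^+(\omega)$. If $\xi\cdot A>0$, then $\xi\cdot h>0$ by Lemma~\ref{lem:cone}. If $\xi\cdot A=0$, then $\xi_N^2\geqslant0$ forces $\xi_N=jA$, with $j$ odd. As $k(\xi)\geqslant1$, we get $\xi=jA+\sum\pm E_i$. The area of $A$ exceeds the sum of the areas of the $E_i$, because $\kappa$ has positive area. Hence $j>0$, and again $\xi\cdot h>0$. So $\K^+(\omega)\subset\K^+(h)$, and equality holds since each set contains one vector from every pair $\pm\xi$ in $\K$.
\end{proof}

\section{Obstructions}\label{sec:obstructions}

Until Section~\ref{sec:proofs}, $Z$ is a closed 4-manifold with $b_1=0$ and $b^+=1$, and $\Sigma\subset Z$ is a surface of genus $g$ and self-intersection $n>0$. We write $H=L_Z$, identified with $H^2(Z;\Z)/\mathrm{Tor}$, and we put
\[
v=[\Sigma]\in H,\qquad c=c(\Sigma)=n+2-2g .
\]
The hypothesis of Theorem~\ref{thm:closed} is that $c>0$. For a spin$^c$ structure $\s$, let $\xi(\s)\in H$ be the image of $c_1(\s)$. Each characteristic vector arises from the same positive number of spin$^c$ structures.

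\subsection{Monopoles near a surface of positive square}

Choose a metric, a complex 1-form $\vartheta$, and a closed real 2-form $\lambda$ representing a class $\Lambda\in H\otimes\R$. Let $M_\s$ be the moduli space of solutions to
\begin{equation}\label{eq:SW}
D_{\mathsf{A}}\Psi+\rho(\vartheta)\Psi=0,\qquad \rho\big((F_{\mathsf{A}}+2\pi i\lambda)^+\big)=(\Psi\Psi^*)_0 ,
\end{equation}
where $\mathsf{A}$ is a connection on the determinant line of $\s$ and $\rho$ is Clifford multiplication. Its expected dimension is $2k(\xi)-2$, where $\xi=\xi(\s)$.

The \emph{period point} of the metric is the self-dual harmonic class of square $1$ that pairs positively with $v$. The invariant defined by $M_\s$ is denoted $\SW^+(\s)$ when $\xi-\Lambda$ pairs negatively with the period point, and $\SW^-(\s)$ when it pairs positively. With suitable sign conventions, the wall-crossing formula \cite{KM,LL} reads
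\begin{equation}\label{eq:wall}
\SW^+(\s)-\SW^-(\s)=1\qquad\text{if }\xi(\s)\in\K .
\end{equation}

The next lemma combines the neck-stretching of Kronheimer and Mrowka \cite{KM} with Witten's analysis of K\"ahler surfaces \cite{Wi}. Related holomorphic descriptions of monopoles appear in \cite{MOY}. Its point is that certain moduli spaces are empty.

\begin{lemma}\label{lem:neck}
Let $\Lambda\in H\otimes\R$ and $q\in\R$. There are a form $\lambda$ representing $\Lambda$, a form $\vartheta$, and a metric with period point arbitrarily close to $v/\sqrt n$, with the following property. If $M_\s\neq\emptyset$ and $\xi=\xi(\s)$ satisfies $(\xi-\Lambda)^2\geqslant q$, then
\begin{equation}\label{eq:three}
\xi\cdot v=\Lambda\cdot v,\qquad\text{or}\qquad c\leqslant\xi\cdot v<\Lambda\cdot v,\qquad\text{or}\qquad \Lambda\cdot v<\xi\cdot v\leqslant-c .
\end{equation}
The property persists under small perturbations of the metric and of the equations.
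\end{lemma}

\begin{proof}
\textbf{The model.} Give $\Sigma$ a complex structure. Identify its normal bundle with a Hermitian holomorphic line bundle $\nu$ of degree $n$ whose curvature is $-i\mu$, with $\mu$ an area form. Away from the zero section, let $t$ be the logarithm of the norm and $\theta$ the connection form. Then $dt+i\theta$ has type $(1,0)$ and $d\theta=-\mu$. Let $f(t)$ be a function with $f'<0$, equal to $1-e^{2t}$ for $t\ll0$ and to $e^{-t}$ for $t\geqslant1$. Then
\[
\Omega=-d(f\theta)=-f'\,dt\wedge\theta+f\mu
\]
extends to a K\"ahler form on $\nu$. We use the Hermitian metric with fundamental form $\Omega/f$, which is cylindrical for $t\geqslant1$.

Let $K_\nu$ be the canonical bundle. A spin$^c$ structure on $\nu$ has positive spinors $\Psi=(\alpha,\beta)$ in $\Omega^{0,0}(\mathcal B)\oplus\Omega^{0,2}(\mathcal B)$, for a line bundle $\mathcal B$. The connection $\mathsf A$ on $K_\nu^{-1}\otimes\mathcal B^2$ is determined by the Chern connection and a connection $b$ on $\mathcal B$. The operators $\sqrt2(\bar\partial_b+\bar\partial_b^*)$ and $D_{\mathsf A}$ have the same symbol, and their difference does not depend on $(\mathcal B,b)$. Every bundle map from positive to negative spinors is Clifford multiplication by a complex 1-form. So we can choose $\vartheta$ with
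\[
D_{\mathsf A}+\rho(\vartheta)=\sqrt2(\bar\partial_b+\bar\partial_b^*),
\]
and this $\vartheta$ is translation invariant for $t\geqslant1$.

Let $N_T=\{t\leqslant T\}\subset\nu$. For $T\geqslant2$ write $Z=N_T\cup X$, and extend the metric and $\vartheta$ over $X$ independently of $T$. Let $\psi$ be a cut-off function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. The form $\Omega_R=-d(\psi(t-R)f\theta)$ is closed, has type $(1,1)$, is supported in $N_R$, and represents $2\pi v$. The class $\Lambda-(\Lambda\cdot v)v/n$ vanishes on $N_T$. So we may take $\lambda$ to be a multiple of $\Omega_0$ plus a form supported in the interior of $X$.

The form $\Omega_T$ is bounded in $L^1$, and $\|\Omega_T^-\|_{L^2}=O(e^{-T})$. In particular the anti-self-dual part of the class $v$ tends to zero, so the period point tends to $v/\sqrt n$ as $T\to\infty$.

\smallskip
\textbf{Estimates.} Below, $C$ denotes positive constants independent of $T$ and $\s$. Take a solution of \eqref{eq:SW} with $(\xi-\Lambda)^2\geqslant q$, and put $G=\frac{i}{2\pi}F_{\mathsf A}-\lambda$. This is a closed form in the class $\xi-\Lambda$. The Weitzenb\"ock formula and the maximum principle give $|\Psi|\leqslant C$, hence $|G^+|\leqslant C$. Therefore
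\[
\|G\|_{L^2}^2=2\|G^+\|^2_{L^2}-(\xi-\Lambda)^2\leqslant CT .
\]
Pairing $G$ with $\Omega_T$ gives $|(\xi-\Lambda)\cdot v|\leqslant C+C\sqrt T e^{-T}\leqslant C$. Together with $(\xi-\Lambda)^2\geqslant q$, this confines $\s$ to a finite set independent of $T$.

On $N_T$ we have $G=a\Omega_0+d\gamma$ with $|a|\leqslant C$. Let $E(t)=\int_{N_t}|G|^2$. For $1\leqslant t\leqslant T$, Stokes' theorem gives
\[
\Big|\int_{N_t}G\wedge G\Big|\leqslant C+\Big|\int_{\partial N_t}\gamma\wedge d\gamma\Big|\leqslant C+CE'(t).
\]
The last step holds because the boundary integral is unchanged if $\gamma$ is replaced by the coexact primitive of $d\gamma|_{\partial N_t}$. Hence $E(t)\leqslant Ct+CE'(t)$. Multiplying by $e^{-t/C}$ and integrating from $t$ to $T$, we find
\begin{equation}\label{eq:growth}
E(t)\leqslant Ct+C^2+e^{(t-T)/C}E(T).
\end{equation}

\smallskip
\textbf{The limit.} It suffices to prove \eqref{eq:three} for a fixed $\s$ that has solutions for a sequence $T\to\infty$. The last term of \eqref{eq:growth} tends to zero for fixed $t$. So the curvatures are bounded in $L^2$ on compact subsets of $\nu$, and the spinors are uniformly bounded. By the usual gauge fixing and elliptic estimates, a subsequence converges on compact sets to a solution on $\nu$, with $\Psi$ bounded and $E(t)\leqslant C(1+t)$. For positive constants $c_0$ and $c_1$ it satisfies
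\[
\bar\partial_b\alpha+\bar\partial_b^*\beta=0,\qquad F_b^{0,2}=c_0\,\bar\alpha\beta,\qquad G\wedge\Omega=c_1f\,(|\beta|^2-|\alpha|^2)\,\mathrm{vol}.
\]
Applying $\bar\partial_b$ to the first equation gives $c_0|\alpha|^2\beta+\bar\partial_b\bar\partial_b^*\beta=0$. Pair this with $\chi^2\beta$, where $\chi(t)$ decreases from $1$ to $0$ on $[R,2R]$ with $|d\chi|\leqslant2/R$. By the Cauchy--Schwarz inequality,
\[
\int\chi^2\big(|\alpha|^2|\beta|^2+|\bar\partial_b^*\beta|^2\big)\leqslant C\int|d\chi|^2|\beta|^2\leqslant C/R .
\]
So $\bar\alpha\beta=0$ and $\bar\partial_b^*\beta=0$. Thus $\mathcal B$ is holomorphic, $\alpha$ and $\bar\beta$ are holomorphic sections of $\mathcal B$ and $K_\nu\otimes\mathcal B^{-1}$, and at least one of them vanishes identically.

If a holomorphic line bundle on $\nu$ has a non-zero section, then its degree on $\Sigma$ is non-negative. Indeed, a section that vanishes to order exactly $j$ along $\Sigma$ shows that the degree is at least $jn$. Now $\deg K_\nu=-c$ and $\xi\cdot v=c+2\deg\mathcal B$. So $\alpha\neq0$ implies $\xi\cdot v\geqslant c$, and $\beta\neq0$ implies $\xi\cdot v\leqslant-c$.

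Finally, $\Omega-\Omega_R$ is supported in $\{t\geqslant R-1\}$ and is $O(e^{-t})$, while $E(t)$ grows at most linearly. Letting $R\to\infty$ in $\int G\wedge\Omega_R=2\pi(\xi-\Lambda)\cdot v$ gives
\[
2\pi(\xi-\Lambda)\cdot v=c_1\int_\nu f\,(|\beta|^2-|\alpha|^2).
\]
The three alternatives in \eqref{eq:three} now correspond to $\Psi=0$, $\alpha\neq0$ and $\beta\neq0$.

For fixed large $T$ and nearby equations, the a priori bounds leave finitely many $\s$ to consider. By compactness, emptiness of $M_\s$ is an open condition. This proves the last assertion.
\end{proof}

We recover the adjunction inequality and the bound of Strle \cite{St}.

\begin{corollary}\label{cor:SW}
Let $\xi=\xi(\s)$ lie in $\K$. If $\SW^+(\s)\neq0$, then $\xi\cdot v\geqslant c$. If $\SW^-(\s)\neq0$, then $\xi\cdot v\leqslant-c$. Consequently, if $c>0$, then $v$ is regular, and $\SW^+(\s)$ equals $1$ for $\xi\in\K^+(v)$ and $0$ otherwise.
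\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:neck} with $q=(\xi-\Lambda)^2$. A class $\Lambda$ with $\Lambda\cdot v>\xi\cdot v$ gives the first claim, and one with $\Lambda\cdot v<\xi\cdot v$ gives the second. If $c>0$, the invariants $\SW^\pm(\s)$ cannot both be non-zero, and we conclude by \eqref{eq:wall}.
\end{proof}

\subsection{Input from $PU(2)$ monopoles}

Let $\Lambda$ be an integral cohomology class, and let $-2\pi i\lambda$ be the curvature of a connection on the corresponding line bundle. The reducible $PU(2)$ monopoles of \cite{FL1} are the solutions of \eqref{eq:SW}, with one more parameter, an automorphism $\tau$ of the bundle of self-dual forms close to the identity. The metric, the Clifford map, $\tau$ and $\vartheta$ are taken to be generic; generic choices are dense \cite{Fe}. We need the following special case of the Feehan--Leness formula.

\begin{theorem}[{\cite[Theorem 1.2(c)]{FL2}}]\label{thm:FL}
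Let $Z$ be closed, with $b_1=0$, $b^+=1$ and signature $\sigma$. Suppose that the mod $2$ class $\Lambda+w_2(Z)$ has no torsion integral lift. For generic parameters, let $q$ be the maximum of $(\xi(\s)-\Lambda)^2$ over all $\s$ with $M_\s\neq\emptyset$. Let $S$ be the set of those $\s$ with $M_\s\neq\emptyset$ that attain it, and suppose that $M_\s$ has dimension zero for $\s\in S$. Put $r=-q-3$ and $i=\Lambda^2-\sigma-3$. If $p\geqslant0$ is an integer with
\[
2r<2p\leqslant r+\tfrac12(r+i)-2,
\]
then for all $x\in H\otimes\R$ we have
\[
\sum_{\s\in S}\epsilon(\s)\;\#M_\s\;\big((\xi(\s)-\Lambda)\cdot x\big)^p=0 .
\]
Here $\#M_\s$ is the signed count, and the sign $\epsilon(\s)$ depends only on $\xi(\s)$.
\end{theorem}

In \cite{FL2} the maximum is first taken over spin$^c$ structures with non-zero invariant, and a conjectural property called effectiveness is assumed. As explained there after the statement, that assumption is not needed when the maximum is taken over non-empty moduli spaces, as above. All reducibles then lie in the top Uhlenbeck level, and \cite[Theorem 3.33]{FL2} applies.

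\begin{prop}\label{prop:gauge}
Suppose that $c>0$. Let $\xi\in\K^+(v)$ have $k(\xi)=1$, and let $A\in H$ satisfy
\[
A\cdot v>0,\qquad A^2<0,\qquad \xi\cdot A+A^2\geqslant0,\qquad \xi\cdot A-A^2\geqslant4 .
\]
Then there is a non-zero $B\in H$ with $\xi+2B\in\K^+(v)$, $2B\cdot v\leqslant A\cdot v$ and $A\cdot B\leqslant B^2$.
\end{prop}

\begin{proof}
Suppose that there is no such $B$. Blow up $Z$ twice away from $\Sigma$, with exceptional classes $e_1,e_2$, and let $\Lambda$ be an integral lift of $\xi+A$. The class $\Lambda+w_2$ is non-zero on $e_1$, so it has no torsion lift. Apply Lemma~\ref{lem:neck} to the blow-up with $q=A^2-2$, and perturb to generic parameters.

Let $\s$ have $M_\s\neq\emptyset$ and $(\xi(\s)-\Lambda)^2\geqslant A^2-2$. Write $\xi(\s)=\xi+2B+j_1e_1+j_2e_2$, with $B\in H$ and $j_1,j_2$ odd. Then
\begin{equation}\label{eq:level}
(\xi(\s)-\Lambda)^2=A^2+4(B^2-A\cdot B)-j_1^2-j_2^2,
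\end{equation}
so $A\cdot B\leqslant B^2$. The class $\xi(\s)-\Lambda$ is non-zero, so for generic parameters $M_\s$ is regular and has no reducibles. Hence $k(\xi(\s))\geqslant1$, and so $\xi+2B\in\K$. Since $\Lambda\cdot v>0$ and $c>0$, \eqref{eq:three} gives
\[
0<(\xi+2B)\cdot v\leqslant(\xi+A)\cdot v .
\]
By our assumption $B=0$, and then $j_1,j_2\in\{\pm1\}$ by \eqref{eq:level}.

Conversely, let $\xi(\s)$ be one of the four vectors $\xi\pm e_1\pm e_2$. Then $M_\s$ has dimension zero. Since $(\xi(\s)-\Lambda)\cdot v=-A\cdot v<0$, we may assume that the period point lies on the side that defines $\SW^+$. So $\#M_\s=1$ by Corollary~\ref{cor:SW}. Thus $q=A^2-2$ in Theorem~\ref{thm:FL}, and $S$ consists of all spin$^c$ structures over these four vectors.

As $k(\xi)=1$, we compute $r=-A^2-1$ and $i=A^2+2\xi\cdot A+7$. The inequalities in Theorem~\ref{thm:FL} become
\[
-2A^2-2<2p\leqslant\xi\cdot A-A^2 .
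\]
They hold for $p=(\xi\cdot A-A^2)/2\geqslant2$. Spin$^c$ structures over the same vector contribute with the same sign. So we obtain a non-trivial linear relation among the $p$-th powers of the four linear forms $-A\pm e_1\pm e_2$.

Any three of these forms are linearly independent. Hence, viewing them as points of the projective plane that they span, for each of them there is a conic through the other three that misses it. It follows that their $p$-th powers are linearly independent for $p\geqslant2$. This is a contradiction.
\end{proof}

\subsection{Proof of part (i) of Theorem~\ref{thm:knots}}\label{sec:proofs}

We first show that $v$ can be put in general position.

\begin{lemma}\label{lem:perturb}
Suppose that $c>0$. Let $D$ be the set of elements of $\K^+(v)$ that minimize $\xi\cdot v$. Let $u\in v^\perp$, and suppose that $\xi\cdot u$ has a unique minimum on $D$, at $\kappa$. Then for all large integers $\ell$, the vector $\omega=\ell v+u$ is represented by a surface $\Sigma'$ of positive square with $c(\Sigma')>0$. Moreover $\K^+(\omega)=\K^+(v)$, and $\kappa$ is the unique element of this set that minimizes $\xi\cdot\omega$.
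\end{lemma}

\begin{proof}
Take $\ell$ push-offs of $\Sigma$ that meet pairwise in $n$ positive points, and resolve the intersections. The result has class $\ell v$ and $c=\ell\,c(\Sigma)$. Tube it to a fixed surface in $Z\setminus\Sigma$ representing $u$. This changes $c$ by a constant, so we obtain $\Sigma'$ for $\ell$ large.

If $\xi\in\K$, then $|\xi\cdot v|\geqslant1$, and the component of $\xi$ orthogonal to $v$ has square at least $-(\xi\cdot v)^2/n-m$. Hence $|\xi\cdot u|\leqslant C|\xi\cdot v|$ for a constant $C$. The remaining claims follow, since $\xi\cdot v$ takes integer values.
\end{proof}

\begin{theorem}\label{thm:chamber}
Let $Z$ and $\Sigma$ be as in Theorem~\ref{thm:closed}. Then $L_Z$ can be identified with $\mathrm{I}_{1,m}$ or $U$ so that $v=[\Sigma]$ is standard, $\eta(v)\leqslant g$, and $\K^+(v)=\K^+(h)$. In the case of $U$, we write $h$ for the vector $(1,1)$.
\end{theorem}

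\begin{proof}
Surgery on circles that avoid $\Sigma$ and form a basis of $H_1(Z)/\mathrm{Tor}$ does not change the pair $(L_Z,v)$. So we may assume that $b_1(Z)=0$. By Corollary~\ref{cor:SW}, $v$ is regular and
\begin{equation}\label{eq:strle}
\xi\cdot v\geqslant c(\Sigma)\qquad\text{for all }\xi\in\K^+(v).
\end{equation}

Suppose that $H$ is even. Then $0$ is characteristic and does not lie in $\K$, so $m=1$ and $H\cong U$. We can arrange that $v=(a,b)$ with $a,b\geqslant1$. All elements of $\K$ have positive square, so $\K^+(v)=\K^+(h)$. Applying \eqref{eq:strle} to $\xi=(2,2)$ gives $\eta(v)\leqslant g$, by \eqref{eq:genus}.

Now suppose that $H$ is odd. The set $D$ is finite, and differences of its elements lie in the definite lattice $v^\perp$. So some $u\in v^\perp$ separates the points of $D$. Let $\omega$ and $\kappa$ be given by Lemma~\ref{lem:perturb}.

We claim that $k(\kappa)=1$. Otherwise put $s=k(\kappa)-1\geqslant1$ and blow up $s$ times, away from the surface representing $\omega$. In the blow-up, the minimizers for $\omega$ are the vectors $\kappa+\sum j_ie_i$ with $j_i$ odd and $\sum(j_i^2-1)/8\leqslant s$. For odd $j$ we have $(j^2-1)/8\geqslant-(j+1)/2$, with equality only for $j\in\{-1,-3\}$. So $\sum j_i\geqslant-3s$, with equality only for $\kappa'=\kappa-3\sum e_i$.

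Lemma~\ref{lem:perturb} with $u=-\sum e_i$ now gives a vector $\omega'$, represented by a surface with $c>0$, whose unique minimizer is $\kappa'$. We have $k(\kappa')=1$, $\kappa'\cdot e_1=3$ and $\omega'\cdot e_1=1$. Proposition~\ref{prop:gauge}, applied to $\omega'$ with $\xi=\kappa'$ and $A=e_1$, yields $B\neq0$ with $\kappa'+2B\in\K^+(\omega')$ and $2B\cdot\omega'\leqslant1$. Then $B\cdot\omega'\leqslant0$, which contradicts the uniqueness of the minimizer. This proves the claim.

We are now in the setting of Section~\ref{sec:termination}. Let $C$ be effective and not exceptional, with $C^2<0$. Then $\kappa\cdot C\geqslant-C^2\geqslant1$. The number $\kappa\cdot C-C^2$ is even, and it equals $2$ only when $C$ is exceptional, so it is at least $4$. Proposition~\ref{prop:gauge}, applied to $\omega$ with $\xi=\kappa$ and $A=C$, gives an effective $B$ of at most half the area of $C$ with $B\cdot C\leqslant B^2$. So $(*)$ holds.

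By Proposition~\ref{prop:lattice}, $\K^+(v)=\K^+(\omega)=\K^+(h)$ for a line class $h$. By Lemma~\ref{lem:reduce} we may take $v$ to be standard. Applying \eqref{eq:strle} to $\xi=f_m$ gives $c(v)\geqslant c(\Sigma)$, that is, $\eta(v)\leqslant g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knots} (i)]
Let $X$ be a positive definite filling of $S^3_n(K)$, and let $X_n(K)$ be the trace of the surgery. The closed manifold $Z=X_n(K)\cup-X$ has $b^+=1$. A slice surface for $K$ and the core of the 2-handle form a surface $\Sigma\subset Z$ of square $n$ and genus at most $g$. In the exact sequence
\[
H_2(X)\longrightarrow H_2(Z)\longrightarrow H_2(Z,X)\cong\Z ,
\]
the second map is intersection with $\Sigma$. Since $L_X$ is non-degenerate, it follows that $L_X\cong-[\Sigma]^\perp$. Now apply Theorem~\ref{thm:chamber}.
\end{proof}

\section{Constructions}\label{sec:constructions}

\subsection{Curves on rational surfaces}

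Standard vectors are represented by symplectic surfaces, by work of B.-H. Li and T.-J. Li \cite{LiLi}. We deduce the existence of complex curves from Harbourne's theorem \cite[Theorem III.1]{Ha}. It concerns a nef class $F$ on a rational surface with an effective anticanonical divisor $D$. If $F\cdot D\geqslant2$, then $|F|$ has no base points. If $F\cdot D=1$ and $|F|$ has no fixed component, then $|F|$ has a single base point, which lies on $D$.

\begin{prop}\label{prop:curve}
Every standard vector $v$ is the class of a smooth connected curve $C$ of genus $\eta(v)$ in $\cp^1\times\cp^1$, or in a blow-up $R$ of $\cp^2$ at distinct points. In the second case $C$ can be taken transverse to the exceptional curves.
\end{prop}

\begin{proof}
The case of $U$ is classical. Otherwise, blow up $m$ points of a smooth plane cubic, and let $D\subset R$ be its proper transform, which has class $f_m$. Choose the points so that $\mathrm{Pic}(R)\to\mathrm{Pic}(D)$ is injective. Then every other irreducible curve meets $D$.

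We have $f_j=D+e_{j+1}+\dots+e_m$. So \eqref{eq:decomp} writes $v$ as a non-negative combination of nef classes, $D$ and the $e_i$. Since $v\cdot D>0$ and $v\cdot e_i\geqslant0$, the class $v$ is nef. If $c(v)\geqslant2$, then $|v|$ has no base points. Its general member is smooth and transverse to the $e_i$ by Bertini's theorem, and it is connected because $v^2>0$.

Suppose that $c(v)=1$. By the Kawamata--Viehweg theorem $H^1(R,v-D)=0$, so the general member of $|v|$ meets $D$ transversely in a single point $x$. Every component of this member meets $D$, so it is reduced and irreducible. By Riemann--Roch $\dim|v|\geqslant1$, so $|v|$ has no fixed component. Hence $x$ is the only base point, and the general member is smooth there. By injectivity, $x$ lies on no $e_i$. We conclude by Bertini's theorem as before. The genus is given by adjunction and \eqref{eq:genus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
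Part (i) follows from Theorem~\ref{thm:chamber} and Proposition~\ref{prop:curve}. For the other parts we may assume that $b_1(Z)=0$, since $\Sigma'$ can be moved off the surgery circles. Apply Corollary~\ref{cor:SW} to $\Sigma\subset Z$ and to $C\subset R$. On both manifolds $\SW^+$ is the indicator function of $\K^+(h)$. With \eqref{eq:wall}, this proves (iii).

In (ii), the class $[C']$ lies in the same half of the positive cone as $h$, and $c_1(R)\in\K^+(h)$. Corollary~\ref{cor:SW}, applied to $\Sigma'$, gives
\[
[C']^2+2-2g(C')=c_1(R)\cdot[C']\geqslant[C']^2+2-2g(\Sigma').\qedhere
\]
\end{proof}

\subsection{Fillings constructed from curves}

Let $R$ be a rational surface, and suppose that $X_n(K)$ is embedded in $R$ so that its generator represents $v$. Let $W$ be the closure of the complement, with its orientation reversed. Then $\partial W=S^3_n(K)$, and $H_j(W)\cong H^{4-j}(R,X_n(K))$. So $H_2(W)$ is the lattice $-v^\perp$, the group $H_3(W)$ vanishes, and $H_1(W)$ is cyclic of order the divisibility of $v$.

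Part (ii) of Theorem~\ref{thm:knots} therefore follows from the next two propositions. For the uniform choice of $t$, recall from Lemma~\ref{lem:standard} that only finitely many vectors need to be considered. In both propositions $v$ is standard, $n=v^2$, and $C\subset R$ is the curve of Proposition~\ref{prop:curve}.

\begin{prop}
There is a knot $K$ of slice genus at most $\eta(v)$ such that $X_n(K)$ embeds in $R$, representing $v$.
\end{prop}

\begin{proof}
Suppose first that $R$ is a blow-up of $\cp^2$. The map $C\to\cp^2$ is an immersion. So projection from a general point $o$ gives a simple branched covering $\varphi\colon C\to\cp^1$, of degree $a$, which is unbranched over the finite set $S$ of images of the blown-up points.

Join the branch values to a base point by disjoint arcs. The monodromies are transpositions that generate a transitive group, so some $a-1$ of them already do so. Let $\Delta'$ be a disk that contains the corresponding arcs and $S$, and no other branch value. Then $\varphi^{-1}(\Delta')$ is connected with Euler characteristic $1$, so it is a disk.

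Let $\Delta$ be the complementary disk. The lines through $o$ that lie over $\Delta$, with $o$ removed, form a copy of $\Delta\times\C$ in $R$. A large bidisk $B^4$ in it meets $C$ exactly in $\varphi^{-1}(\Delta)$. This is a surface of genus $\eta(v)$ bounded by a knot $K\subset\partial B^4$. The union of $B^4$ with a neighborhood of the disk $\varphi^{-1}(\Delta')$ is $X_n(K)$.

If $R=\cp^1\times\cp^1$, we project to the first factor, and take $S$ to be the image of the intersection of $C$ with a general horizontal line. The rest of the argument is the same.
\end{proof}

\begin{prop}
Let $g\geqslant\eta(v)$. For all large $t$ there is $k$ such that $X_n(gP_t)$ embeds in $R\#k\cpbar$, representing $v$.
\end{prop}

\begin{proof}
Since $C$ is smooth, $C^2>0$ and $R$ is simply connected, $\pi_1(R\setminus C)$ is abelian by Nori's theorem \cite[Proposition 3.27]{No}. So it is generated by a meridian. This remains true after we add trivial handles to $C$ to obtain a surface $\Sigma$ of genus $g$.

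Let $F$ be $\Sigma$ with an open disk removed. A neighborhood of $\Sigma$ is $F\times D^2$ with a 2-handle attached along $\partial F\times\{0\}$. Choose a standard system of curves $a_i,b_i$ on $F$, and distinct points $z,z'\in\partial D^2$. We can choose the product structure on $F\times D^2$ so that the curves $a_i\times\{z\}$ and $b_i\times\{z'\}$ are null-homotopic in the exterior of $\Sigma$. They then bound generically immersed disks there.

Blow up all the double points of this family of disks. The disks become embedded and disjoint. Each further blow-up at a point of a disk lowers its framing by one. So for every large $t$ we can arrange that all framings are $-t$ relative to the surfaces $F\times\{z\}$ and $F\times\{z'\}$. None of these blow-ups meets $\Sigma$.

Neighborhoods of the $2g$ disks are 2-handles that cancel the 1-handles of $F\times D^2$, and the result is a 4-ball. In its boundary, a parallel copy of $F$ is a boundary sum of $g$ plumbings of two unknotted annuli with $t$ full twists each. (For $t=1$ this is the usual Lefschetz fibration of the ball with positive Hopf bands.) So $\partial F=gP_t$, and adding the remaining 2-handle of the neighborhood of $\Sigma$ gives $X_n(gP_t)$.
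\end{proof}

\subsection{Further examples}\label{sec:examples}

The lattices $\mathscr T_n$ and $\mathscr C_n$ that Golla and Scaduto attach to the trefoil and the cinquefoil are $L(3;1^{9-n})$ and $L(4;2,1^{12-n})$, where exponents denote repeated entries \cite[Section 4]{GS}. For every $g\geqslant1$ and $n\leqslant 4g+2$, the vector $(g+2;g,1^{4g+4-n})$ has square $n$ and genus $g$, and attains the rank bound of Lemma~\ref{lem:standard}.

For $g\leqslant1$, Theorem~\ref{thm:knots} covers every positive integer slope. If $n=1$, then $a\leqslant3$, and the only standard vectors are $(1)$ and $(3;1^8)$, with zeros appended. This is Fr\o yshov's list $\langle1\rangle^k$, $E_8\oplus\langle1\rangle^k$, here with no hypothesis on torsion. If $g=2$ and $n=3$, then Lemma~\ref{lem:standard} shows that $L(v)$ has rank at most $10$ once the summands $\langle1\rangle$ are removed. So the lattices $\Gamma_{12}\oplus\langle3\rangle\oplus\langle1\rangle^k$, left undecided in \cite{GS}, do not occur.

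To compare with Strle's bound, let $v_0=(4;2,1^{11})$, so that $v_0^2=1$ and $-v_0^\perp=\Gamma_{12}$. Every characteristic vector pairs oddly with $v_0$. For a surface in the class $\ell v_0$, inequality \eqref{eq:strle} therefore allows $2g-2=\ell^2-\ell$. But no isometry makes $\ell v_0$ standard, because $\Gamma_{12}$ is not in the list for $n=1$. By Theorem~\ref{thm:chamber}, every such surface satisfies $2g-2\geqslant\ell^2$, in every closed 4-manifold with this intersection form.

\subsection{Final remarks}

An Enriques surface has $b^+=1$ and contains two tori of square zero that meet once. Resolving the union of the first with $g-1$ parallel copies of the second gives a surface of genus $g$ and square $2g-2$. The intersection form is even of rank $10$, so it is not that of a rational surface. Hence Theorem~\ref{thm:closed} is false for $\Sigma^2=2g-2$, for every $g\geqslant2$.

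We prove no obstruction for $n\leqslant2g-2$. In that range Lemma~\ref{lem:neck} permits monopoles with $|\xi\cdot v|\leqslant2g-2-n$, and wall-crossing does not determine their number. Our construction also gives no explicit values of $t$ and $k$ in Theorem~\ref{thm:knots} (ii). It would be interesting to know which of the lattices $L(v)$ fill surgeries on other fixed knots, such as torus knots.

\end{document}
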